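\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\Aut}{\mathrm{Aut}}

\title[Stationary Measures on Shifts]{Stationary Measures on Shifts and the
Characteristic Measures Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B10, 37A35, 37A15}
\keywords{subshift, automorphism, characteristic measure, stationary measure, entropy}

\begin{document}

\begin{abstract}
A measure on a symbolic system is characteristic if all automorphisms of the
system preserve it. Cyr, Kra, and Petite found a characteristic measure of
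maximal entropy on each subshift factor of a well-approximable language stable
shift. We give a short proof of their theorem, based on elementary properties
of entropy. The proof makes no use of the approximation hypothesis, and so it
applies to every $\Z$-shift on a finite alphabet. This answers a question of
Frisch and Tamuz.
\end{abstract}

\maketitle

\section{Introduction}

The averaging argument of Kryloff and Bogoliouboff~\cite{KB} produces an
invariant probability measure for a homeomorphism of a compact metric space, and
it extends to any amenable group of homeomorphisms. The automorphism group of a
shift can contain nonabelian free groups, and so this argument does not produce
a measure preserved by all of the automorphisms. Frisch and Tamuz call such a
measure \emph{characteristic}, and in~\cite[Question 1.3]{FT} they ask whether
one exists on every shift.

Positive answers are known for several classes. On a mixing shift of finite
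type, the measure of maximal entropy is unique~\cite{Parry} and hence
characteristic. Frisch and Tamuz~\cite{FT} settled the case of zero entropy.
Later work studies a shift $X$ through the shifts of finite type $X_n$ defined
by its words of length $n$. Cyr and Kra~\cite{CK} found a characteristic measure
of maximal entropy when $X$ is \emph{language stable}, meaning that the sequence
$(X_n)_{n\in\N}$ has arbitrarily long constant runs. This property need not pass
to factors. To treat factors, Cyr, Kra, and Petite~\cite{CKP} call $X$
\emph{well-approximable at rate $\alpha$} if $X_n=X_{n+\alpha(n)}$ for
infinitely many $n$, and they prove the following result.

\begin{theorem}[{\cite[Theorem 1.2 and Proposition 4.12]{CKP}}]
\label{th:CKP}
If a shift $X$ is well-approximable at a sufficiently fast rate, then each
subshift factor of $X$ carries a characteristic measure of maximal entropy.
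\end{theorem}

Their proof approximates the factor by sofic shifts and compares the periodic
points of these shifts with those of their images under an automorphism. It then
uses a decomposition into transitive pieces, equidistribution of periodic
points, and a diagonal argument. The resulting rate is ineffective, although an
explicit rate suffices if maximal entropy is not
required~\cite[Theorem 4.6]{CKP}. More recently, Coles, Cyr, Kra, and
Pavlov~\cite{CCKP} obtained characteristic measures, not necessarily of maximal
entropy, from a stability condition on the periodic points of the shifts $X_n$.

We give a proof of Theorem~\ref{th:CKP} that works directly on the factor,
without approximating shifts or periodic points. It uses nothing about the
factor except that it is a shift.

\begin{theorem}
\label{th:main}
Every shift on a finite alphabet carries a characteristic measure of maximal
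entropy.
\end{theorem}

This contains Theorem~\ref{th:CKP} for every choice of rate. It also answers the
question of Frisch and Tamuz, as well as~\cite[Question 4.16]{CKP} on factors of
arbitrary language stable shifts.

Given finitely many automorphisms, the Kryloff-Bogoliouboff argument does
produce a measure of maximal entropy that is \emph{stationary}, meaning that it
is the average of its images under these automorphisms. The main step is to show
that such a measure is already invariant.

\begin{theorem}
\label{th:stationary}
Let $(X,\sigma)$ be a shift and let $\varphi_1,\dots,\varphi_r$ be automorphisms
of $X$. If a $\sigma$-invariant Borel probability measure $\mu$ on $X$ satisfies
\[
\mu=\frac1r\sum_{i=1}^r(\varphi_i)_*\mu,
\]
then $(\varphi_i)_*\mu=\mu$ for $i=1,\dots,r$.
\end{theorem}

The idea is that if the images of $\mu$ differ, then by concavity the entropy of
any sufficiently fine partition can be lowered by a fixed amount by applying one
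of the $\varphi_i$. Starting with the partition into words of length $2n+1$, we
can repeat this a number of times proportional to $n$. The entropy per symbol
then falls below the entropy of $\mu$, which no automorphism can achieve.

The ingredients have well-known sources. Stationary measures, and the entropy
that detects their failure to be invariant, go back to Furstenberg~\cite{F63};
the quantity $\Delta$ in Section~\ref{sec:proof} is this entropy computed on a
finite partition. Theorem~\ref{th:stationary} is a form of \emph{stiffness} in
the sense of~\cite{F98}, restricted to $\sigma$-invariant measures. Proving
invariance by forcing this entropy to vanish is a familiar strategy, both for
random walks on groups~\cite{KV} and in Ledrappier's invariance principle
(see~\cite{Ledrappier}). Among results on characteristic measures, the closest
argument is that of Frisch and Tamuz~\cite{FT}, who play the finite range of an
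automorphism against the sublinear growth of the logarithm of the number of
words. Here the sublinear quantity is instead the excess of the block entropy of
$\mu$ over its linear term, and so no assumption of zero entropy is needed.

In Section~\ref{sec:background} we collect the standard facts that we use, and
in Section~\ref{sec:proof} we prove Theorems~\ref{th:stationary}
and~\ref{th:main}.

\section{Shifts, automorphisms, and entropy}
\label{sec:background}

\subsection{Shifts and partitions}

Let $\CA$ be a finite set, give $\CA^\Z$ the product topology, and define
$\sigma\colon\CA^\Z\to\CA^\Z$ by $(\sigma x)_j=x_{j+1}$. A \emph{shift}, or
\emph{subshift}, is a nonempty closed set $X\subseteq\CA^\Z$ with $\sigma X=X$.
A \emph{subshift factor} of $X$ is a shift that is the image of $X$ under a
continuous map commuting with $\sigma$.

Throughout, measures are Borel probability measures, and partitions are finite
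partitions of $X$ into clopen sets. A partition $\CQ$ \emph{refines} $\CP$ if
each element of $\CQ$ lies in an element of $\CP$. For $n\geq0$, let $\CP_n$
denote the partition of $X$ according to the word $x_{-n}\cdots x_n$. Two
measures that agree on the elements of every $\CP_n$ are equal.

\subsection{Automorphisms and their ranges}

The group $\Aut(X)$ of \emph{automorphisms} consists of the homeomorphisms of
$X$ that commute with $\sigma$. A measure $\mu$ on $X$ is \emph{characteristic}
if $\varphi_*\mu=\mu$ for all $\varphi\in\Aut(X)$.

By the Curtis-Hedlund-Lyndon Theorem~\cite{Hedlund}, each $\varphi\in\Aut(X)$
has a \emph{range}: an integer $R\geq1$ such that $x_{j-R}\cdots x_{j+R}$
determines both $(\varphi x)_j$ and $(\varphi^{-1}x)_j$ for all $x\in X$ and
$j\in\Z$. Any larger integer is also a range. In particular, the coordinates of
$\varphi x$ in $[-m-R,m+R]$ determine those of $x$ in $[-m,m]$. Writing
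$\varphi^{-1}\CQ=\{\varphi^{-1}B\colon B\in\CQ\}$, we thus have for all $m\geq0$
that
\begin{equation}
\label{eq:refine}
\text{if $\CQ$ refines $\CP_{m+R}$, then $\varphi^{-1}\CQ$ refines $\CP_m$.}
\end{equation}

\subsection{Entropy and invariant measures}
\label{sec:entropy}

For a measure $\mu$ and a partition $\CQ$, set
\[
H_\mu(\CQ)=-\sum_{B\in\CQ}\mu(B)\log\mu(B),
\]
where $0\log0=0$. This quantity is continuous and concave in $\mu$, does not
decrease when $\CQ$ is refined, and satisfies
$H_{\varphi_*\mu}(\CQ)=H_\mu(\varphi^{-1}\CQ)$ for $\varphi\in\Aut(X)$.

Let $\CM(X)$ denote the set of $\sigma$-invariant measures on $X$. It is
nonempty, convex, weak* compact, and preserved by $\Aut(X)$. For
$\mu\in\CM(X)$, the entropy of a block of consecutive coordinates is subadditive
in the length of the block, and so the \emph{entropy} of $\mu$ satisfies
\begin{equation}
\label{eq:inf}
h(\mu):=\lim_{n\to\infty}\frac{H_\mu(\CP_n)}{2n+1}
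=\inf_{n\geq0}\frac{H_\mu(\CP_n)}{2n+1}\leq\log|\CA|.
\end{equation}
If $\varphi\in\Aut(X)$ has range $R$, then~\eqref{eq:refine} gives
$H_{\varphi_*\mu}(\CP_{m+R})\geq H_\mu(\CP_m)$ for all $m$, and hence
$h(\varphi_*\mu)\geq h(\mu)$. Applying this also to $\varphi^{-1}$ and
$\varphi_*\mu$, we obtain
\begin{equation}
\label{eq:same}
h(\varphi_*\mu)=h(\mu)\quad\text{for all }\varphi\in\Aut(X)\text{ and }\mu\in\CM(X).
\end{equation}

By~\eqref{eq:inf}, the function $h$ is an infimum of continuous concave
functions, and so it is upper semicontinuous and concave. Therefore the set
$\CM_{\max}(X)\subseteq\CM(X)$ on which $h$ attains its maximum is nonempty,
compact, and convex. By~\eqref{eq:same}, it is preserved by $\Aut(X)$. Its
elements are the \emph{measures of maximal entropy}; by the variational
principle~\cite[Theorem 8.6]{Walters}, their entropy equals the topological
entropy of $X$.

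\section{Characteristic measures for arbitrary shifts}
\label{sec:proof}

\subsection{Obtaining invariance from stationarity}

We begin with a form of the strict concavity of entropy in which the gap is
uniform over all sufficiently fine partitions. It amounts to the standard fact
that relative entropy does not decrease under refinement, and we include the
proof.

\begin{lemma}
\label{lem:drop}
Let $\nu_1,\dots,\nu_r$ be measures on a shift $X$ that are not all equal, and
let $\mu$ be their average. There exist $\ell\geq0$ and $\delta>0$ such that
every partition $\CQ$ refining $\CP_\ell$ satisfies
\[
\min_{1\leq i\leq r}H_{\nu_i}(\CQ)\leq H_\mu(\CQ)-\delta.
\]
\end{lemma}

\begin{proof}
Sets that are null for $\mu$ are null for each $\nu_i$, and we omit them from
all partitions. Let $f(t)=t\log t$, which is strictly convex on $[0,\infty)$.
Since $\mu$ is the average of the $\nu_i$, we have
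\[
\Delta(\CQ):=H_\mu(\CQ)-\frac1r\sum_{i=1}^rH_{\nu_i}(\CQ)
=\frac1r\sum_{i=1}^r\sum_{B\in\CQ}\mu(B)\,f\Bigl(\frac{\nu_i(B)}{\mu(B)}\Bigr).
\]
Choose $\ell$ such that the $\nu_i$ do not all agree on $\CP_\ell$. For each
$C\in\CP_\ell$ the $r$ numbers $\nu_i(C)/\mu(C)$ have average $1$, and for some
$C$ they are not all equal. As $f(1)=0$, strict convexity gives
$\delta:=\Delta(\CP_\ell)>0$.

Suppose that $\CQ$ refines $\CP_\ell$. For each $C\in\CP_\ell$ and each $i$,
Jensen's inequality with weights $\mu(B)/\mu(C)$ gives
\[
\sum_{B\in\CQ,\;B\subseteq C}\mu(B)\,f\Bigl(\frac{\nu_i(B)}{\mu(B)}\Bigr)
\geq\mu(C)\,f\Bigl(\frac{\nu_i(C)}{\mu(C)}\Bigr).
\]
Summing over $C$ and averaging over $i$, we obtain $\Delta(\CQ)\geq\delta$. The
statement follows, since the least of the numbers $H_{\nu_i}(\CQ)$ is at most
their average.
\end{proof}

We now apply the lemma repeatedly, keeping the measure fixed and changing the
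partition.

\begin{proof}[Proof of Theorem~\ref{th:stationary}]
If the measures $\nu_i=(\varphi_i)_*\mu$ are all equal, then they equal their
average $\mu$ and we are done. Suppose that they are not. Take $\ell$ and
$\delta$ from Lemma~\ref{lem:drop}, and let $R$ be a common range for
$\varphi_1,\dots,\varphi_r$. Since $H_{\nu_i}(\CQ)=H_\mu(\varphi_i^{-1}\CQ)$,
the lemma and~\eqref{eq:refine} show that whenever $m\geq\ell$ and $\CQ$ refines
$\CP_{m+R}$, there is an index $i$ such that
\begin{equation}
\label{eq:step}
H_\mu(\varphi_i^{-1}\CQ)\leq H_\mu(\CQ)-\delta
\quad\text{and}\quad
\varphi_i^{-1}\CQ\text{ refines }\CP_m.
\end{equation}

Let $k\in\N$ and set $n=\ell+kR$. Starting from $\CQ=\CP_n$,
apply~\eqref{eq:step} with $m=n-R,\,n-2R,\,\dots,\,\ell$ in turn, each time
replacing $\CQ$ by $\varphi_i^{-1}\CQ$. If $i_1,\dots,i_k$ are the indices
chosen, then the final partition is $\psi^{-1}\CP_n$, where
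$\psi=\varphi_{i_1}\circ\dots\circ\varphi_{i_k}\in\Aut(X)$, and the entropy has
dropped by at least $k\delta$. Using~\eqref{eq:same}, and then~\eqref{eq:inf}
for the $\sigma$-invariant measure $\psi_*\mu$, we have
\[
h(\mu)=h(\psi_*\mu)
\leq\frac{H_{\psi_*\mu}(\CP_n)}{2n+1}
=\frac{H_\mu(\psi^{-1}\CP_n)}{2n+1}
\leq\frac{H_\mu(\CP_n)}{2n+1}-\frac{k\delta}{2(\ell+kR)+1}.
\]
The two ends of this chain do not involve $\psi$, and $\ell$, $\delta$, and $R$
do not depend on $k$. Letting $k\to\infty$ gives
$h(\mu)\leq h(\mu)-\delta/(2R)$, a contradiction since $h(\mu)$ is finite.
\end{proof}

\subsection{Passing to the full automorphism group}

It remains to find stationary measures of maximal entropy and to use
compactness.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $X$ be a shift and set $K=\CM_{\max}(X)$. By Section~\ref{sec:entropy}, this
set is nonempty, compact, convex, and preserved by $\Aut(X)$. Thus for any
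$\varphi_1,\dots,\varphi_r\in\Aut(X)$, the formula
\[
T\nu=\frac1r\sum_{i=1}^r(\varphi_i)_*\nu
\]
defines a continuous affine map $T\colon K\to K$. Fix $\nu\in K$ and let
$\mu\in K$ be a weak* limit point of the averages
$\mu_N=\frac1N\sum_{j=0}^{N-1}T^j\nu$. Since
$T\mu_N-\mu_N=(T^N\nu-\nu)/N$ tends to $0$, we have $T\mu=\mu$. By
Theorem~\ref{th:stationary}, each $\varphi_i$ preserves $\mu$.

It follows that the closed sets $\{\mu\in K\colon\varphi_*\mu=\mu\}$, indexed by
$\varphi\in\Aut(X)$, have the finite intersection property. As $K$ is compact,
some measure lies in all of them. This measure is characteristic and has maximal
entropy.
\end{proof}

Theorem~\ref{th:CKP} follows by applying Theorem~\ref{th:main} to the factor.

\subsection{Remarks and a remaining question}

The proof of Theorem~\ref{th:main} shows more generally that every nonempty
compact convex subset of $\CM(X)$ that is preserved by $\Aut(X)$ contains a
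characteristic measure. For example, there is one in the closed convex hull of
the $\Aut(X)$-orbit of any $\sigma$-invariant measure.

The proof of Theorem~\ref{th:stationary} uses that the shift is
one-dimensional: the total drop $k\delta$ is comparable to the number of
coordinates defining $\CP_n$. For a $\Z^d$-shift with $d\geq2$, that number has
order $k^d$ and the argument gives no contradiction.

Finally, our proof does not identify the characteristic measure with a limit of
measures on the shifts of finite type $X_n$. In particular, it does not settle
the following question of Cyr, Kra, and Petite.

\begin{question}[{\cite[Question 4.17]{CKP}}]
For a mixing shift $X$, must each weak* limit point of the measures of maximal
entropy of the shifts $X_n$ be characteristic for $X$?
\end{question}

\end{document}
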